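\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\PR}{{\bf Prob}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{maintheo}{{\sc Theorem}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Propagation of chaos for Slater determinant diffusions]
{Propagation of chaos for Slater determinant diffusions and
K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

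\begin{document}

\begin{abstract}
We prove the mean field limit proposed by Berman and \"Onnheim for
$N=\dim H^0(X,L^k)$ Brownian particles on a polarized manifold
$(X,L)$ which repel each other through the logarithm of the Slater
determinant. The result holds in every dimension, at every positive
temperature, and uniformly in time. The limit is a drift-diffusion
equation coupled to the complex Monge-Amp\`ere equation, and we show
that it has global smooth solutions. When $L=K_X$, the empirical
measure therefore tends to the K\"ahler-Einstein volume form as the
time and the number of particles tend to infinity in any manner.
\end{abstract}

\maketitle

This article is about a dynamical construction of K\"ahler-Einstein
metrics. Berman \cite{Be1} proved that the K\"ahler-Einstein volume
form of a canonically polarized manifold is the many particle limit
of an explicit Gibbs measure, given by a power of a Slater
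determinant. Berman and \"Onnheim \cite{BO} proposed to reach this
equilibrium by running the associated system of interacting
diffusions, and predicted a deterministic evolution equation for its
empirical measure. They proved the analogous statement for a real
model attached to toric varieties, where the interaction is convex.
Our main result proves the prediction for the complex system itself,
in any dimension and at any positive temperature.

In dimension greater than one the interaction is not a sum over pairs.
The force on a particle is the logarithmic gradient of the holomorphic
section which vanishes at all the other particles. So we need the
limit of $\frac1k\log|s|^2$ for a non-Gaussian random section $s$
with no usable two point function. Feng and Zelditch \cite{FZ} met
this difficulty for $P(\phi)_2$ random polynomials. Their idea was to
remove the scalar factor of the section and to compare the norms that
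remain with a Hilbert norm. The losses are subexponential and
disappear in logarithmic asymptotics, so the limit is the unique
optimizer of the functional that governs the Gaussian case. One step in
our identification of the force resembles this comparison. The explicit joint density of
zeros used in \cite{FZ} is not available here. We obtain the required
norm bounds from a cyclic monotonicity property of Lagrange
interpolation.

We first fix the notation. Let $X$ be a compact connected complex
manifold of dimension $n$, and let $(L,h)\to X$ be a positive
Hermitian line bundle with Chern form $\omega$. We put
$dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that
$\frac1k\log|s|^2_{h^k}$ is $\omega$-plurisubharmonic ($\omega$-psh)
for $0\ne s\in H^0(X,L^k)$. The operators $\nabla,\dv,\Delta$ are
those of the K\"ahler metric $\omega$, and
$dV=\omega^n/\int_X\omega^n$. We identify densities with measures by
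means of $dV$. The space $\mcal(X)$ of probability measures on $X$
carries the Wasserstein distance $d$. If $\mu=\rho\,dV\in\mcal(X)$
with $\rho\in L^r$ for some $r>1$, we write $\phi_\mu$ or $\phi_\rho$
for the bounded $\omega$-psh solution of
\begin{equation}\label{MA}
(\omega+dd^c\phi)^n=\rho\,\omega^n,\qquad \sup_X\phi=0 .
\end{equation}

Let $S_1,\dots,S_N$ be an orthonormal basis of $H^0(X,L^k)$ with
respect to $(h^k,dV)$. For $x=(x_1,\dots,x_N)\in X^N$ put
\begin{equation}\label{PHI}
\Phi(x)=\frac1k\log\big|\det\big(S_i(x_j)\big)\big|^2_{h^k},
\qquad \mu_x=\frac1N\sum_{i=1}^N\delta_{x_i}.
\end{equation}
Fix an inverse temperature $\beta>0$, a function $W\in C^\infty(X)$
and a smooth positive probability density $\rho_0$. The particle
system is
\begin{equation}\label{SDE}
dx_i=\big(\beta\nabla_i\Phi(x)+\nabla W(x_i)\big)\,dt+\sqrt2\,dB_i,
\qquad 1\le i\le N,
\end{equation}
where the $x_i(0)$ are independent with law $\rho_0\,dV$. In other
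words, $x(t)$ is the diffusion on $\{\Phi>-\infty\}$ with generator
$\Delta+\langle\nabla U,\nabla\,\cdot\,\rangle$, where
$U=\beta\Phi+\sum_iW(x_i)$. The predicted limit is
\begin{equation}\label{PDE}
\partial_t\rho=\Delta\rho-\dv\big(\rho\,\nabla(\beta\phi_\rho+W)\big),
\qquad \rho|_{t=0}=\rho_0 .
\end{equation}
By the theorem of Aubin and Yau \cite{Au,Y}, there is a unique smooth
probability density $\rho_\infty$ which is proportional to
$e^{\beta\phi_{\rho_\infty}+W}$. It is a stationary solution of
(\ref{PDE}).

We write $\Ent(\mu|\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu$ for relative
entropy. The Fisher information of a probability density $P$ on $X$
or $X^N$ is $I(P)=4\int|\nabla\sqrt P|^2$. It is $+\infty$ for a
measure without a density.

\subsection{Statement of results}

The first result involves no dynamics. It computes the forces in any
sufficiently regular random configuration. Define probability
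measures on the tangent bundle $TX$ by
$$\Lambda_x=\frac1N\sum_{i=1}^N\delta_{(x_i,\nabla_i\Phi(x))},
\qquad \Lambda(\mu)=(\nabla\phi_\mu)_*\,\mu .$$
The second is defined when $I(\mu)<\infty$, since the density of
$\mu$ then lies in some $L^r$, $r>1$, by Sobolev's inequality.

\begin{maintheo}\label{FORCE}
Along a sequence $k\to\infty$, let $x\in X^N$ be random
configurations with symmetric densities $P_k$ such that
$I(P_k)\le KN$ for a constant $K$. Suppose that $\mu_x$ converges in
probability to a random measure $\mu$. Then
$\E I(\mu)\le\liminf I(P_k)/N$, and $\Lambda_x\to\Lambda(\mu)$ weakly,
in probability.
\end{maintheo}

Next we solve the limit equation.

\begin{maintheo}\label{FLOW}
Equation (\ref{PDE}) has a unique smooth positive solution $\rho_t$
on $X\times[0,\infty)$. Moreover
$\Ent(\rho_t|\rho_\infty)\le Ce^{-ct}$ for some $c,C>0$.
\end{maintheo}

The two theorems are the ingredients of the main result.

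\begin{maintheo}\label{CHAOS}
The system (\ref{SDE}) almost surely never reaches the zero set of
the determinant, and
\begin{equation}\label{UNIF}
\lim_{k\to\infty}\ \sup_{t\ge0}\ \E\,
d\big(\mu_{x(t)},\rho_t\,dV\big)=0 .
\end{equation}
For every $T<\infty$,
\begin{equation}\label{FINITE}
\E\sup_{t\le T}d\big(\mu_{x(t)},\rho_t\,dV\big)
+\E\int_0^T\big|\nabla_1\Phi(x(t))-\nabla\phi_{\rho_t}(x_1(t))\big|\,dt
\longrightarrow0 .
\end{equation}
For fixed $M$, the paths $x_1,\dots,x_M$ converge in law on $[0,T]$
to independent diffusions with initial law $\rho_0\,dV$ and generator
$\Delta+\langle\nabla(\beta\phi_{\rho_t}+W),\nabla\,\cdot\,\rangle$.
\end{maintheo}

If $L=K_X$, then $h$ determines a volume form $e^WdV$ whose Ricci form
is $-\omega$. For $\beta=1$ the equation defining $\rho_\infty$ then
says that $\omega+dd^c\phi_{\rho_\infty}$ is K\"ahler-Einstein. Hence:

\begin{cor}\label{KE}
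Let $L=K_X$ be ample, let $\beta=1$, and let $W$ be as above. For any
times $t_k\to\infty$, the measures $\mu_{x(t_k)}$ converge in
probability to the normalized volume form of the K\"ahler-Einstein
metric of $X$.
\end{cor}

The equilibrium version of Corollary \ref{KE} is the theorem of
\cite{Be1}; see \cite{Be2} for a survey. When $n=1$, equation
(\ref{MA}) is linear and the interaction is essentially the
logarithmic pair interaction. Mean field limits for such interactions
are well developed, with rates and uniformly in time; see
\cite{FHM,Se,BJW,CRS}. Those proofs use the pair structure, and the
proof in \cite{BO} uses convexity. Neither is present in (\ref{SDE})
for $n\ge2$, and we know of no earlier mean field limit for this
system in those dimensions, even for short times. Our use of Fisher
information for compactness follows Fournier, Hauray and Mischler
\cite{FHM}. The main new step is Theorem \ref{FORCE}.

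We do not treat negative $\beta$, which is needed for
K\"ahler-Einstein metrics on Fano manifolds, and our method gives no
rate of convergence in $k$.

\subsection{An example: points repelled by plane curves}

Let $X=\CP^2$ and $L=\mathcal O(1)$ with the Fubini-Study metric, and
let $W=0$. Then $N=\frac12(k+1)(k+2)$. Through $N-1$ general points
there passes exactly one curve of degree $k$. If $\{s_i=0\}$ is the
curve through the points other than $x_i$, then
$\nabla_i\Phi=\frac1k\nabla\log|s_i|^2_{h^k}(x_i)$. Thus each point is
pushed away from the curve through the remaining ones. Here
$\rho_\infty=1$, and we obtain:

\begin{cor}
For any $\beta>0$ and any $t_k\to\infty$, the points $x_i(t_k)$ become
equidistributed in probability with respect to Fubini-Study volume.
\end{cor}

\section{Proof of Theorem \ref{FORCE}}\label{STATIC}

We use the following known facts.

\smallskip
(F1) The set $\kcal$ of $\omega$-psh functions with supremum $0$ is
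compact in $L^1$ and bounded in every $L^p$, $p<\infty$. Convergence
in $\kcal$ implies convergence in $W^{1,1}$. For continuous $\chi$,
the function $u\mapsto\sup_X(u-\chi)$ is continuous on $\kcal$. Every
$\omega$-psh function is a decreasing limit of smooth ones. See
\cite{Ho,GZ}.

\smallskip
(F2) The solution of (\ref{MA}) is H\"older continuous, with exponent
and norm controlled by $r$ and $\|\rho\|_r$ \cite{Ko}. For smooth
$\omega$-psh $\chi$ let
$$\ecal(\chi)=\frac{1}{(n+1)\int_X\omega^n}\sum_{j=0}^n
\int_X\chi\,(\omega+dd^c\chi)^j\wedge\omega^{n-j},$$
and extend $\ecal$ to all $\omega$-psh functions by decreasing limits.
The energy of $\mu\in\mcal(X)$ is
$E(\mu)=\sup_\chi(\ecal(\chi)-\int\chi\,d\mu)$, over smooth
$\omega$-psh $\chi$. If $\mu$ has an $L^r$ density, then $E(\mu)$ is
finite, and $\phi_\mu$ is the only $\omega$-psh function, up to
constants, at which $\ecal-\int\cdot\,d\mu$ is at least $E(\mu)$.
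Equality holds there \cite{BBGZ}.

\smallskip
(F3) For smooth $\omega$-psh $\chi$ put
$\|s\|_\chi^2=\int|s|^2_{h^k}e^{-k\chi}dV$. The Bernstein-Markov
inequality $\sup_X|s|^2_{h^k}e^{-k\chi}\le e^{o(k)}\|s\|^2_\chi$ holds
on $H^0(X,L^k)$. The determinant of $\|\cdot\|^2_\chi$ relative to
$\|\cdot\|^2_{\chi'}$ is
$\exp\big(kN(\ecal(\chi')-\ecal(\chi)+o(1))\big)$ \cite{BB}.

\smallskip
We also fix smoothing operators $R_\ep$. They are defined by
convolving with a radial mollifier of width $\ep$ in finitely many
holomorphic charts and gluing the results with a partition of unity.
For $u\in\kcal$ we have $u\le R_\ep u+C\ep$, and $R_\ep u\to u$ at
every point. By compactness, $R_\ep u\to u$ in $W^{1,1}$ uniformly on
$\kcal$, and the functions $R_\ep u$ have a common Lipschitz constant
$C_\ep$. All of this applies equally on a fixed power $X^M$.

The bound on Fisher information enters only through the next lemma.
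Part (b) is known in Euclidean space \cite{HM}.

\begin{lem}\label{FISHER}
Assume the hypotheses of Theorem \ref{FORCE}.

{\rm(a)} Fix $M$. There are $C,\kappa>0$, independent of $k$, with
the following property. If $f$ is a function on $X^M$ which depends
measurably on $x_{M+1},\dots,x_N$, and $\|f\|_{L^1(X^M)}\le\delta$,
then
$$\PR\big(|f(x_1,\dots,x_M)|>\eta\big)\le C(\delta/\eta)^\kappa .$$

{\rm(b)} $\E I(\mu)\le\liminf I(P_k)/N$.
\end{lem}

\begin{proof}
(a) Let $q$ be the conditional density of $(x_1,\dots,x_M)$ given the
other points. By symmetry $\E I(q)=\frac MNI(P_k)\le KM$. Sobolev's
inequality for $\sqrt q$ gives $\|q\|_r\le C(1+I(q))$ for some
$r=r(M,n)>1$. The set $\{|f|>\eta\}$ has volume at most
$\delta/\eta$, so H\"older's inequality gives (a) with $\kappa=1-1/r$.

(b) Recall that $I(\nu)=\sup_YJ_Y(\nu)$, where
$J_Y(\nu)=-\int(2\dv Y+|Y|^2)\,d\nu$ and $Y$ runs over a countable
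family $Y_1=0,Y_2,\dots$ of smooth vector fields. Fix $m,\lambda$, and
let $\theta_1(\nu),\dots,\theta_m(\nu)$ be proportional to
$e^{\lambda J_{Y_j}(\nu)}$, with sum $1$. Test $I(P_k)$ against the
vector field on $X^N$ whose $i$th component is
$\sum_j\theta_j(\mu_x)Y_j(x_i)$. Since
$\nabla_i\theta_j(\mu_x)=O(1/N)$, convexity of $|\cdot|^2$ gives
$$\frac{I(P_k)}N\ge\E\sum_j\theta_j(\mu_x)J_{Y_j}(\mu_x)-O(1/N).$$
Let $k$, then $\lambda$, then $m$ tend to infinity.
\end{proof}

Almost surely $\Phi(x)>-\infty$. We regard values of sections as
numbers by choosing unit vectors in the fibers. Let
$\ell_1,\dots,\ell_N\in H^0(X,L^k)$ be the Lagrange sections, defined
by $\ell_i(x_j)=\delta_{ij}$. We split off their scalar factors by
writing
\begin{equation}\label{SPLIT}
\frac1k\log|\ell_i|^2_{h^k}=u_i-a_i,\qquad u_i\in\kcal,\quad
a_i=u_i(x_i).
\end{equation}
The function $u_i$ depends only on the points $x_j$ with $j\ne i$. As
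a function of $x_i$, $\Phi$ equals $u_i$ up to a constant. So
$v_i:=\nabla_i\Phi(x)=\nabla u_i(x_i)$. Put
$$\xi_i=(x_i,v_i,u_i,a_i)\in TX\times\kcal\times(-\infty,0],
\qquad\Theta_x=\frac1N\sum_i\delta_{\xi_i}.$$

By (F1) and Lemma \ref{FISHER}(a) with $M=1$, the variables $a_1,v_1$
are tight. Hence so are the random measures $\Theta_x$. Pass to a
subsequence along which $\Theta_x$ converges in law to a random
measure $\Theta$. Its $X$-marginal has the law of $\mu$, and we denote
it by $\mu$ until the end of the argument. By Lemma \ref{FISHER}(b),
$\mu$ almost surely has an $L^r$ density. By symmetry, the law of
$(\xi_1,\dots,\xi_M)$ tends to $\E\,\Theta^{\otimes M}$ for every $M$.

We write $\xi=(y,v,u,a)$ for a point of the space of marks, with
$y\in X$. Apply Lemma \ref{FISHER}(a) to
$f=|u_1-R_\ep u_1|+|\nabla u_1-\nabla R_\ep u_1|$. Since $R_\ep u(y)$
and $\nabla R_\ep u(y)$ are continuous in $\xi$, the resulting bounds
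pass to the limit in $k$. Thus, as $\ep\to0$,
\begin{equation}\label{VALUES}
R_\ep u(y)\to a,\qquad\nabla R_\ep u(y)\to v
\qquad\text{in measure for }\E\,\Theta .
\end{equation}
In particular $a=u(y)$ almost everywhere.

\subsection{Cyclic monotonicity of the Lagrange sections}

\begin{prop}\label{COMMON}
Almost surely there is an $\omega$-psh function $\psi$ such that
\begin{equation}\label{TOUCH}
u-a\le\psi-\psi(y)\quad\text{on }X,\qquad
\text{for $\Theta$-almost every }(y,v,u,a).
\end{equation}
\end{prop}

So one weight controls the sup norms of almost all the Lagrange
sections. We need a lemma on matrices. Its shortest cycle argument is
borrowed from matroid intersection theory (see \cite{Mu}).

\begin{lem}\label{MINORS}
For every $M$ there is $C_M$ with the following property. If a complex
$M\times M$ matrix $A$ has principal minors $|\det A_J|\le t^{|J|}$
for all nonempty $J$, then $|A_{12}A_{23}\cdots A_{M1}|\le C_Mt^M$.
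\end{lem}

\begin{proof}
Let $\lambda$ be the maximum of
$|A_{i_1i_2}A_{i_2i_3}\cdots A_{i_ri_1}|^{1/r}$ over all cycles of
distinct indices, $r\ge1$. It suffices to prove $\lambda\le C t$, and
by homogeneity we may assume $\lambda=1$. Let $d_j\ge1$ be the largest
modulus of a product of entries along a path ending at $j$, the empty
path included. It is finite, and $d_i|A_{ij}|\le d_j$. Replacing
$A_{ij}$ by $d_iA_{ij}/d_j$ changes neither the principal minors nor
the products along cycles. So we may assume that $A$ lies in the
compact set of matrices with all $|A_{ij}|\le1$ and $\lambda=1$.

For such a matrix take a shortest cycle of nonzero entries, with
vertex set $J$. Any other nonzero entry of $A_J$ would produce a
shorter cycle. Hence $\det A_J\ne0$. By compactness,
$\max_J|\det A_J|^{1/|J|}$ has a positive lower bound depending only
on $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{COMMON}]
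We first show that almost surely, for every $M\ge2$,
\begin{equation}\label{CYCLE}
\sum_{i=1}^M\big(u_i(y_{i+1})-a_i\big)\le0\qquad
\Theta^{\otimes M}\text{-almost everywhere},
\end{equation}
where the indices are taken modulo $M$.

At level $k$, let $\Psi$ be $\Phi$ regarded as a function of its first
$M$ variables, normalized to have supremum $0$. It is psh on $X^M$
with respect to the product K\"ahler form, and it depends only on
$x_{M+1},\dots,x_N$. Let
$$D_\ep=\sup\{\Psi(z):z_i\in B(x_i,\ep)\}-\Psi(x_1,\dots,x_M)\ge0,$$
where the balls are open. For every $\delta>0$,
$$D_\ep\le(R_\delta\Psi-\Psi)(x_1,\dots,x_M)+C\delta+C_\delta\ep .$$
By Lemma \ref{FISHER}(a), $D_\ep\to0$ in probability as $\ep\to0$,
uniformly in $k$.

Given $z_j\in B(x_j,\ep)$, put $A_{ij}=\ell_i(z_j)$ for $i,j\le M$.
Replacing $x_j$ by $z_j$ for all $j\in J$ multiplies the Slater
determinant by $\det A_J$. Hence $|\det A_J|\le t\le t^{|J|}$ with
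$t=e^{kD_\ep/2}$. Lemma \ref{MINORS} and (\ref{SPLIT}) give
$$\sum_{i=1}^M\Big(\sup_{B(x_{i+1},\ep)}u_i-a_i\Big)
\le MD_\ep+\frac2k\log C_M .$$
The left side is a lower semicontinuous function of
$(\xi_1,\dots,\xi_M)$, because the supremum of an $\omega$-psh
function on an open set is its essential supremum. Therefore, for
$\eta>0$, the set where the sum in (\ref{CYCLE}) exceeds $2\eta$ has
$\E\,\Theta^{\otimes M}$-measure at most $\sup_k\PR(MD_\ep>\eta)$.
Letting $\ep\to0$ proves (\ref{CYCLE}).

Now fix a realization of $\Theta$ which satisfies (\ref{CYCLE}) and
has $\mu\ll dV$. We adapt Rockafellar's construction of a potential
\cite{Ro}. By Fubini's theorem we can choose a base point $\xi_0$ such
that $u(y_0)>-\infty$ for almost every $\xi$, and such that
(\ref{CYCLE}) holds for almost every cycle through $\xi_0$, of each
length. For $r\ge0$ and $z\in X$ put
$$g_r(z)=\sum_{i=0}^{r-1}\big(u_i(y_{i+1})-a_i\big)+u_r(z)-a_r,
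\qquad f(z)=\sup_{r\ge0}\ \operatorname*{ess\,sup}_{\xi_1,\dots,\xi_r}
g_r(z).$$
The essential supremum refers to $\Theta^{\otimes r}$. Since
$\mu\ll dV$, the sum in $g_r$ is almost always finite, so $g_r$ is
$\omega$-psh.

Closing a chain into a cycle through $\xi$ gives
$f(y)\le a-u(y_0)<\infty$ for almost every $\xi$. So $f$ is finite on
a set of positive volume. Extending a chain by one step gives, for
each $z$,
\begin{equation}\label{STEP}
f(z)\ge f(y)+u(z)-a\qquad\text{for $\Theta$-almost every }\xi .
\end{equation}

Let $\scal\subset L^1(X)$ be the union over $r$ of the supports of the
laws of $g_r$. It consists of $\omega$-psh functions. By Fubini's
theorem, almost every $g_r$ is $\le f$ almost everywhere on $X$. This
is a closed condition in $L^1$, so it holds for every member of
$\scal$. As $f$ is bounded above on a set of positive volume, (F1)
shows that $\scal$ is uniformly bounded above.

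Let $\psi$ be the upper semicontinuous regularization of $\sup\scal$.
It is $\omega$-psh, and by Choquet's lemma it agrees almost everywhere
with the supremum of countably many members of $\scal$. Hence
$\psi\le f$ almost everywhere. Conversely $f\le\psi$, since almost
every $g_r$ lies in $\scal$. So $f=\psi$ almost everywhere for $dV$,
and therefore for $\mu$. By (\ref{STEP}) and Fubini's theorem, for
almost every $\xi$ the inequality (\ref{TOUCH}) holds almost
everywhere on $X$. Both sides are $\omega$-psh, so it holds
everywhere.
\end{proof}

\subsection{Comparison with the Hilbert norms}

We now identify $\psi$.
The sup norm bounds (\ref{TOUCH}) are traded for Hilbert norms at a
cost of $e^{o(k)}$ for each section, and this cost vanishes under
$\frac1{kN}\log$. The argument is also related to the fact that
interpolation nodes with subexponential Lebesgue constants are
asymptotically Fekete \cite{BBCL,BBW}.

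\begin{prop}\label{IDENT}
Almost surely, $\psi-\phi_\mu$ is constant.
\end{prop}

\begin{proof}
By Skorokhod's representation theorem we may fix a realization of
$\Theta$ and deterministic configurations with $\Theta_x\to\Theta$.
Let $\chi,\chi'$ be smooth $\omega$-psh functions with
$\chi'\ge\psi$, and put $D=\|\chi-\chi'\|_\infty$. The function
$$e(\xi)=\sup_X(u-a-\chi')$$
is continuous and bounded below. By (\ref{TOUCH}),
$e(\xi)\le-\psi(y)$ almost everywhere, and $\psi\in L^1(\mu)$ by (F1).
Take $\lambda$ with $\Theta(e=\lambda)=0$, and let
$J=\{i:e(\xi_i)\le\lambda\}$. Denote by $\Gr_\chi$ the Gram
determinant of $(\ell_i)_{i\in J}$ for the norm $\|\cdot\|_\chi$.

By (\ref{SPLIT}), $\|\ell_i\|^2_{\chi'}\le e^{ke(\xi_i)}$. So
Hadamard's inequality gives
$$\Gr_{\chi'}\le\prod_{i\in J}e^{ke(\xi_i)} .$$
The eigenvalues of $\|\cdot\|^2_\chi$ relative to
$\|\cdot\|^2_{\chi'}$ are all at least $e^{-kD}$. The ratio
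$\Gr_\chi/\Gr_{\chi'}$ is at most the product of the $|J|$ largest of
them. By (F3),
$$\Gr_\chi\le\Gr_{\chi'}\,
\exp\Big(kN\big(\ecal(\chi')-\ecal(\chi)+o(1)\big)+kD(N-|J|)\Big).$$
Finally, by (F3) evaluation at $x_j$ has squared norm at most
$e^{k\chi(x_j)+o(k)}$ with respect to $\|\cdot\|_\chi$. Hence
$$1=\big|\det(\ell_i(x_j))_{i,j\in J}\big|^2
\le\Gr_\chi\prod_{j\in J}e^{k\chi(x_j)+o(k)} .$$
We combine the three inequalities, apply $\frac1{kN}\log$, and let
$k\to\infty$. The result is
$$0\le\ecal(\chi')-\ecal(\chi)+D\,\Theta(e>\lambda)
+\int_{\{e\le\lambda\}}\big(e(\xi)+\chi(y)\big)\,d\Theta .$$
Letting $\lambda\to\infty$ gives
$$\ecal(\chi)-\int\chi\,d\mu\le\ecal(\chi')-\int\psi\,d\mu .$$
Now let $\chi'$ decrease to $\psi$ and take the supremum over $\chi$.
We get $E(\mu)\le\ecal(\psi)-\int\psi\,d\mu$, and (F2) finishes the
proof.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{FORCE}}

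A $W^{1,1}$ function is differentiable in the $L^1$ sense almost
everywhere \cite[\S6.1]{EG}. Since $\mu\ll dV$, for $\Theta$-almost
every $\xi$ the mean of
$$z\mapsto|\psi(z)-\psi(y)-d\psi_y(z-y)|$$
over the coordinate ball $B(y,\ep)$ is $o(\ep)$, in each of our
charts around $y$. By (\ref{TOUCH}) and $a=u(y)$, the function
$(\psi-\psi(y))-(u-u(y))$ is nonnegative. The sub-mean value
inequality for $u$ shows that its mean over $B(y,\ep)$ is at most
$o(\ep)+C\ep^2$. Thus $u$ is also differentiable at $y$ in the $L^1$
sense, with differential $d\psi_y$. It follows that
$\nabla R_\ep u(y)\to\nabla\psi(y)$. By (\ref{VALUES}) and Proposition
\ref{IDENT}, $v=\nabla\phi_\mu(y)$ almost everywhere.

We have shown that every limit in law of $\Lambda_x$ almost surely has
the form $\Lambda(\nu)$, where $\nu$ is its projection to $X$. Return
to the random measure $\mu$ of the theorem. Any limit in law of the
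tight pairs $(\Lambda_x,\Lambda(\mu))$ consists of two measures of
this form with the same projection. The two measures are therefore
equal, and $\Lambda_x\to\Lambda(\mu)$ in probability. \qed

\section{The limit equation}\label{LIMIT}

We write $b=\nabla(\beta\phi_\rho+W)$. The trace of $dd^c\phi$ is a
fixed positive multiple of $\Delta\phi$, so $\dv b\ge-C_0$ with $C_0$
independent of $\rho$.

We shall use the following stability estimate twice. Let $\sigma,\rho$
be bounded probability densities, and suppose that $\phi_\rho\in C^2$
and $\omega+dd^c\phi_\rho\ge c\,\omega$. Then
\begin{equation}\label{STAB}
\|\nabla(\phi_\sigma-\phi_\rho)\|_2\le C(c)\,\|\sigma-\rho\|_2 .
\end{equation}
Indeed, put $f=\phi_\sigma-\phi_\rho$. Integration by parts for
bounded $\omega$-psh functions gives
$$\int f(\rho-\sigma)\,\omega^n=\sum_{j=0}^{n-1}\int df\wedge d^cf
\wedge(\omega+dd^c\phi_\rho)^j\wedge(\omega+dd^c\phi_\sigma)^{n-1-j}.$$
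All the terms are nonnegative. Keep the one with $j=n-1$, and apply
Poincar\'e's inequality on the left side.

\subsection{A priori estimates}

Fix $p=2n+2$.

\begin{prop}\label{APRIORI}
Let $\rho$ be a smooth positive solution of (\ref{PDE}) on $[0,T)$,
with $T<\infty$. Then $\rho\le C$ and
$\|\phi_\rho\|_{C^\alpha}\le C$, where $C$ and $\alpha\in(0,1)$ are
independent of $T$. Moreover $\rho\ge1/C_T$ and
$\|\nabla\rho_t\|_p\le C_T$.
\end{prop}

\begin{proof}
Write $\phi=\phi_\rho$. The inequality of the arithmetic and geometric
means gives $\Delta\phi\ge c\rho^{1/n}-C$. At a spatial maximum of
$\rho$ we therefore have $\partial_t\rho\le\rho(C-c\rho^{1/n})$. This
bounds $\rho$ from above, and (F2) gives the H\"older bound.

Since $\phi$ is bounded and $\Delta\phi\ge-C$, we have
\begin{equation}\label{KATO}
|\nabla\phi|^2\le C\Delta e^\phi+C .
\end{equation}
So $F=\log\rho$ satisfies
$$\partial_tF-\Delta F=|\nabla F|^2-\langle\nabla F,b\rangle-\dv b
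\ge-\tfrac14|b|^2-\dv b\ge-\Delta q-C,$$
where $q=\beta\phi+C_1e^\phi$ is bounded in $C^\alpha$. For
$0<\tau\le T$ the heat semigroup satisfies
$\|e^{\tau\Delta}\Delta q\|_\infty\le
C_T\tau^{-1+\alpha/2}\|q\|_{C^\alpha}$. This is integrable in $\tau$,
and Duhamel's formula gives $F\ge-C_T$. From here on the constants may
depend on $T$.

Put $m=1+\|\nabla\rho\|_p$ and $r=p(1+\frac2n)$. We claim that at each
time
\begin{equation}\label{GRAD}
\|\nabla\phi\|_r\le Cm .
\end{equation}
We use the differential inequality behind the gradient estimates of
\cite{Bl,CH}. At a given point choose normal coordinates in which the
new metric is diagonal, with entries $\lambda_i=1+\phi_{i\bar i}$. Let
$\Delta'=\sum\lambda_i^{-1}\partial_i\partial_{\bar i}$, and put
$$z=\sum_i|\phi_i|^2,\qquad S=\sum_i\lambda_i^{-1},\qquad
Q=\sum_i|\phi_i|^2/\lambda_i .$$
Differentiating (\ref{MA}) gives
$$\Delta'z\ge\sum_{i,j}|\phi_{ij}|^2/\lambda_i-K_0zS-C|\nabla F|z^{1/2},$$
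where $K_0\ge0$ bounds the curvature of $\omega$. Also
$z_i=\sum_j\phi_{ij}\phi_{\bar j}+(\lambda_i-1)\phi_i$. Let
$H(s)=(K_0+1)s-s^2/2$ and $w=e^{-H(\phi)}z$. Since $\Delta'\phi=n-S$,
completing a square gives
\begin{align*}
e^H\Delta'w\ge{}&\sum_{i,j}\frac{|\phi_{ij}-H'\phi_i\phi_j|^2}{\lambda_i}
+z\big(Q+(H'-K_0)S\big)\\
&-(n+2)H'z-C|\nabla F|z^{1/2}.
\end{align*}
Here $H'(\phi)\ge K_0+1$ because $\phi\le0$, and
$Q+S=\sum(1+|\phi_i|^2)/\lambda_i\ge n(z/\rho)^{1/n}$. Hence
$$\Delta'w\ge c\,w^{1+1/n}-C(1+|\nabla F|)\,w^{1/2}.$$
Put $\gamma=\frac12+\frac1n$. Multiply by $w^{\gamma(p-1)-1/2}$ and
integrate against $\rho\,dV$, for which $\Delta'$ is self-adjoint. The
left side becomes nonpositive, so
$$\int w^{\gamma p}\rho\,dV\le
C\int(1+|\nabla F|)\,w^{\gamma(p-1)}\rho\,dV .$$
H\"older's inequality and the two-sided bound on $\rho$ give
$\|w^\gamma\|_p\le Cm$. This implies (\ref{GRAD}).

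Let $Y=\rho b$, so that $\|Y\|_r\le Cm$. Integrating (\ref{KATO})
gives $\|b\|_2\le C$. Also $\|\dv b\|_1\le2C_0$, since $\dv b\ge-C_0$
has mean zero. Thus $\|\dv Y\|_1\le Cm$. We interpolate between the
heat kernel estimates
$$\|\nabla e^{\tau\Delta}\dv Y\|_r\le C\tau^{-1}\|Y\|_r,\qquad
\|\nabla e^{\tau\Delta}\dv Y\|_1\le C\tau^{-1/2}\|\dv Y\|_1 .$$
As $1<p<r$, there is $\theta\in(0,1)$ with
$\frac1p=\theta+\frac{1-\theta}r$. Duhamel's formula gives
$$m(t)\le C+C\int_0^t(t-s)^{-1+\theta/2}m(s)\,ds .$$
Gronwall's lemma for integrable kernels now bounds $m$ on $[0,T)$.
\end{proof}

\subsection{Proof of Theorem \ref{FLOW}}

Let $\mathcal B_R$ be the set of probability densities with
$\rho\ge1/R$ and $\|\rho\|_{W^{1,p}}\le R$. Since $p>2n$, the theorem
of Chen and He \cite{CH} says that $\phi_\rho$ is bounded in $W^{3,p}$
for $\rho\in\mathcal B_R$. (For $n=1$ this is linear theory.) In
particular $\phi_\rho$ is bounded in $C^{2,\alpha'}$, with
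$\alpha'=1-2n/p$, and $\omega+dd^c\phi_\rho\ge c_R\,\omega$.

The difference of two such potentials solves a uniformly elliptic
linear equation with H\"older coefficients. By Schauder's estimate and
(\ref{STAB}), the map $\rho\mapsto\nabla\phi_\rho$ is Lipschitz from
$\mathcal B_R$ to $C^1$. So $\rho\mapsto\dv(\rho b)$ is Lipschitz from
$\mathcal B_R$ to $L^p$. The contraction principle, applied to
Duhamel's formula in $W^{1,p}$, gives a unique solution with initial
value in $\mathcal B_R$, for a time depending only on $R$. For smooth
initial data it is smooth, by alternating elliptic and parabolic
Schauder estimates. Proposition \ref{APRIORI} then extends it to all
times.

For the convergence we use the entropy comparison familiar from mean
field Langevin dynamics (see \cite{Ch}). Let
$$\fcal(\rho)=\beta E(\rho)+\Ent(\rho|e^WdV),$$
and let $\hat\rho$ be the probability density proportional to
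$e^{\beta\phi_\rho+W}$. By (F2),
$E(\sigma)\ge E(\rho)-\int\phi_\rho(\sigma-\rho)\,dV$. Therefore
$$\fcal(\sigma)-\fcal(\rho)\ge
\Ent(\sigma|\hat\rho)-\Ent(\rho|\hat\rho).$$
We have $\hat\rho_\infty=\rho_\infty$. Taking each of the two
arguments in turn to be $\rho_\infty$, we find
\begin{equation}\label{SAND}
\Ent(\sigma|\rho_\infty)\le\fcal(\sigma)-\fcal(\rho_\infty),\qquad
\fcal(\rho)-\fcal(\rho_\infty)\le\Ent(\rho|\hat\rho).
\end{equation}
The first variation of $E$ is $-\phi_\rho$, so along the flow
\begin{equation}\label{DISS}
\frac d{dt}\fcal(\rho_t)=-\int|Y_t|^2\rho_t\,dV,\qquad
Y_t:=\nabla\log(\rho_t/\hat\rho_t).
\end{equation}
The functions $\log\hat\rho_t$ are bounded uniformly in $t$. By the
Holley-Stroock perturbation lemma, the measures $\hat\rho_t$ satisfy a
logarithmic Sobolev inequality with a uniform constant. So the right
side of (\ref{DISS}) is at most $-c\Ent(\rho_t|\hat\rho_t)$. By
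(\ref{SAND}), $\fcal(\rho_t)-\fcal(\rho_\infty)$ decays exponentially,
and hence so does $\Ent(\rho_t|\rho_\infty)$. \qed

\subsection{Uniqueness of weak solutions}

\begin{prop}\label{UNIQUE}
Let $\mu_t$, $0\le t\le T$, be a continuous path in $\mcal(X)$ with
$\mu_0=\rho_0\,dV$ and
\begin{equation}\label{CLASS}
\int_0^T\Big(I(\mu_t)+\int|\nabla\phi_{\mu_t}|^2d\mu_t\Big)dt<\infty .
\end{equation}
If $\mu_t$ solves (\ref{PDE}) in the sense of distributions, then
$\mu_t=\rho_t\,dV$.
\end{prop}

\begin{proof}
Write $\mu_t=\sigma_t\,dV$ for almost every $t$. Let $b$ be the drift
of $\sigma$, and put $Y=\sigma b-\nabla\sigma$. Then
$\partial_t\sigma=-\dv Y$, and $g=(|\nabla\sigma|^2+|Y|^2)/\sigma$ is
integrable on $X\times[0,T]$.

We first show that $\sigma$ is bounded. Let $\zeta$ be a continuous
nonincreasing function of compact support on $[0,\infty)$, with
$\zeta(0)=1$. For $q\ge2$ and $\lambda>0$ define $\Gamma$ by
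$$\Gamma(0)=\Gamma'(0)=0,\qquad
\Gamma''(s)=q(q-1)s^{q-2}\zeta(s/\lambda).$$
Then $s\Gamma''\le(q-1)\Gamma'$. So $G=s\Gamma'-\Gamma$ satisfies
$0\le G\le(q-1)\Gamma$.

Let $\sigma^\ep$ and $Y^\ep$ be obtained by applying the heat
semigroups on functions and on $1$-forms for time $\ep\le1$. Then
$$\frac d{dt}\int\Gamma(\sigma^\ep)\,dV
=\int\Gamma''(\sigma^\ep)\langle\nabla\sigma^\ep,Y^\ep\rangle\,dV .$$
We have $|Y^\ep|\le Ce^{\ep\Delta}|Y|$, and likewise for
$\nabla\sigma^\ep$. Since $s\Gamma''(s)$ is bounded, the
Cauchy-Schwarz inequality bounds the integrand by $Ce^{\ep\Delta}g$,
which converges in $L^1$. So we may let $\ep\to0$. For almost every
$t$ we get
\begin{align*}
\int\Gamma(\sigma_t)\,dV-\int\Gamma(\rho_0)\,dV
&\le\int_0^t\!\!\int\langle\nabla G(\sigma),b\rangle\,dV\,ds\\
&\le C_0(q-1)\int_0^t\!\!\int\Gamma(\sigma)\,dV\,ds .
\end{align*}
The last step uses $\dv b\ge-C_0$, together with $b\in L^2(X)$ and
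$0\le G(\sigma)\in W^{1,2}(X)$ at almost every time. Apply Gronwall's
lemma, and let $\lambda\to\infty$ and then $q\to\infty$. This gives
$\sigma_t\le e^{C_0t}\sup\rho_0$.

It follows that $f=\sigma-\rho$ lies in $L^2(0,T;W^{1,2})$ and that
$\partial_tf$ lies in its dual. Hence
$$\frac12\frac d{dt}\|f\|_2^2=-\|\nabla f\|_2^2+\int\big\langle\nabla f,\
f\nabla(\beta\phi_\rho+W)+\beta\sigma\nabla(\phi_\sigma-\phi_\rho)
\big\rangle\,dV .$$
By (\ref{STAB}) the right side is at most $C_T\|f\|_2^2$. Since $f$
vanishes at $t=0$, it vanishes identically.
\end{proof}

\section{Propagation of chaos}\label{DYNAMIC}

\subsection{Estimates for the particle system}

Let $\theta$ be a smooth convex function with $\theta(s)=s$ for
$s\ge0$ and $\theta(s)=-1$ for $s\le-2$. The functions
$\Phi_m=\theta(\Phi+m)-m$ are smooth on $X^N$, decrease to $\Phi$, and
satisfy $\Delta\Phi_m\ge-CN$. Let $U_m$ and $x^m(t)$ be defined like
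$U$ and $x(t)$, with $\Phi_m$ in place of $\Phi$. The processes $x^m$
and $x$ can be coupled to agree until the first time $\tau_m$ at which
$\Phi\le-m$. Their laws at time $t$ are symmetric, and we denote them
by $P^m_t$ and $P_t$. We take $m$ so large that
$\sup\Phi_m=\sup\Phi$.

\begin{lem}\label{PARTICLE}
For fixed $k$ and $T$, $\PR(\tau_m\le T)\to0$ as $m\to\infty$.
Moreover
\begin{equation}\label{BOUNDS}
\E\int_0^T|\nabla\Phi(x(t))|^2dt\le C_TN,\qquad
\int_0^TI(P_t)\,dt\le C_TN .
\end{equation}
The same bounds hold for $\Phi_m$, $x^m$ and $P_t^m$, uniformly in
$m$.
\end{lem}

\begin{proof}
By (F1), $\sup u\le\int u\rho_0\,dV+C$ for all $\omega$-psh $u$.
Applying this to one variable of $\Phi$ after another gives
$\sup\Phi\le\E\,\Phi(x(0))+CN$. Next,
$$\Delta\Phi_m+\langle\nabla U_m,\nabla\Phi_m\rangle
\ge\tfrac\beta2|\nabla\Phi_m|^2-CN .$$
So It\^o's formula gives, for any stopping time $\tau\le T$,
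$$\E\big(\sup\Phi-\Phi_m(x^m(\tau))\big)
+\frac\beta2\,\E\int_0^\tau|\nabla\Phi_m(x^m(t))|^2dt\le C_TN .$$
The choice $\tau=\min(\tau_m,T)$ shows that
$(m+\sup\Phi)\PR(\tau_m\le T)\le C_TN$. As $m\to\infty$ it also gives
the first bound in (\ref{BOUNDS}). The choice $\tau=T$ gives that
bound for $x^m$.

The Fokker-Planck equation for $P^m_t$ has smooth coefficients, and
$$\frac d{dt}\Ent(P^m_t|dV^{\otimes N})
=-I(P^m_t)-\int\Delta U_m\,dP^m_t\le-I(P^m_t)+CN .$$
The entropy is nonnegative, and initially it is $N\Ent(\rho_0|dV)$.
This gives the second bound for $P^m_t$. It passes to $P_t$ because
$P^m_t\to P_t$ in total variation and $I$ is lower semicontinuous.
\end{proof}

\subsection{Proof of Theorem \ref{CHAOS} on bounded time intervals}

Lemma \ref{PARTICLE} shows that $x(t)$ is defined for all $t$ and
avoids the zero set of the determinant. For $f\in C^\infty(X)$, It\^o's
formula shows that
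\begin{equation}\label{MART}
\int f\,d\mu_{x(t)}-\int f\,d\mu_{x(0)}-\int_0^t\!\!\int_{TX}
\big(\Delta f+\langle\beta v+\nabla W,\nabla f\rangle\big)\,
d\Lambda_{x(s)}\,ds
\end{equation}
is a martingale with quadratic variation $O(t/N)$. By (\ref{BOUNDS}),
\begin{equation}\label{SECOND}
\E\int_0^T\!\!\int_{TX}|v|^2\,d\Lambda_{x(t)}\,dt\le C_T .
\end{equation}
So the paths $t\mapsto\mu_{x(t)}$ are tight in $C([0,T],\mcal(X))$.
Take a subsequence which converges in law. By Skorokhod's theorem we
may assume that it converges almost surely to a path $\mu_t$, on some
probability space $\Omega$. For each $k$, $\Lambda_x$ is a function of
$\mu_x$, and a configuration with law $P_t$ is recovered by labelling
the atoms of $\mu_{x(t)}$ at random.

For fixed $t$ and $K$, Theorem \ref{FORCE} applies along those $k$ for
which $I(P_t)\le KN$. Fatou's lemma and (\ref{BOUNDS}) then give
$\E\int_0^TI(\mu_t)\,dt\le C_T$. For each $k$, the set of $t\le T$
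with $I(P_t)>KN$ has measure at most $C_T/K$. Letting $k$ and then $K$
tend to infinity, we conclude that
\begin{equation}\label{INMEAS}
\Lambda_{x(t)}\to\Lambda(\mu_t)\qquad
\text{in measure on }\Omega\times[0,T].
\end{equation}
By (\ref{SECOND}) and Fatou's lemma, (\ref{CLASS}) holds almost
surely. By (\ref{SECOND}) again, in (\ref{INMEAS}) the integrals of
continuous functions of $(t,y,v)$ with linear growth in $v$ converge
in $L^1(\Omega\times[0,T])$.

We can therefore pass to the limit in (\ref{MART}). Almost surely
$\mu_t$ solves (\ref{PDE}), and $\mu_0=\rho_0\,dV$ by the law of large
numbers. Proposition \ref{UNIQUE} gives $\mu_t=\rho_t\,dV$. This limit
does not depend on the subsequence, so the first term of
(\ref{FINITE}) tends to $0$. For the second term, test (\ref{INMEAS})
against $|v-\nabla\phi_{\rho_t}(y)|$ and use symmetry.

Finally, the paths $(x_1,\dots,x_M)$ are tight by (\ref{BOUNDS}) and
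symmetry. By (\ref{FINITE}), each of their limits solves the
martingale problem of $M$ independent copies of the diffusion in the
theorem. That problem has smooth coefficients, so its solution is
unique.

\subsection{Completion of the proof: large times}

Here we use Berman's equilibrium theorem \cite{Be1} (see also
\cite{Be2}). Let $\beta'>0$, and let $\nu$ be a smooth positive volume
form. The theorem states that
\begin{equation}\label{BERMAN}
-\frac1N\log\int e^{\beta'\Phi}d\nu^{\otimes N}\longrightarrow
\min_{\mcal(X)}\big(\beta'E+\Ent(\cdot|\nu)\big).
\end{equation}
It also states that, under the normalization of
$e^{\beta'\Phi}\nu^{\otimes N}$, the measure $\mu_x$ satisfies a large
deviation principle with speed $N$ and rate function
$\beta'E+\Ent(\cdot|\nu)$ minus its minimum.

Let $\gamma_k$ and $\gamma_k^m$ be the probability measures
proportional to $e^UdV^{\otimes N}$ and $e^{U_m}dV^{\otimes N}$. Put
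$h_k(t)=\frac1N\Ent(P_t|\gamma_k)$.

\begin{lem}\label{ENTROPY}
For every $T\ge0$,
$$\limsup_{k\to\infty}\ \sup_{t\ge T}h_k(t)\le
\fcal(\rho_T)-\fcal(\rho_\infty).$$
\end{lem}

\begin{proof}
We first bound $h_k(0)$. Reveal the points $x_j(0)$ one at a time.
Each martingale difference of $\Phi(x(0))$ has the form
$u(x_j)-\int u\rho_0\,dV$, where $u$ is $\omega$-psh and is determined
by the earlier points. By (F1), these differences are uniformly
bounded above and have bounded conditional variances. Hence, for
$0<\beta'\le1$,
$$\log\E\,e^{\beta'\Phi(x(0))}\le\beta'\,\E\,\Phi(x(0))+C\beta'^2N .$$
Apply (\ref{BERMAN}) with $\nu=\rho_0\,dV$, and let $\beta'\to0$. We
get $\limsup(-\frac1N\E\,\Phi(x(0)))\le E(\rho_0)$. Together with
(\ref{BERMAN}) for $\beta'=\beta$ and $\nu=e^WdV$, this gives
$$\limsup_{k\to\infty}h_k(0)\le\fcal(\rho_0)-\fcal(\rho_\infty).$$

Let $Y_s$ be the vector field in (\ref{DISS}). The function
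$\Ent(P^m_s|\gamma^m_k)$ is nonincreasing in $s$, and its derivative
is
$$-\int|\nabla\log P^m_s-\nabla U_m|^2dP^m_s\le
\int\sum_i\Big(2\dv Y_s+2\langle Y_s,\nabla_iU_m\rangle+|Y_s|^2\Big)
dP^m_s ,$$
where $Y_s$ and $\dv Y_s$ are evaluated at $x_i$. Integrate over
$[0,T]$ and let $m\to\infty$. The right side converges by Lemma
\ref{PARTICLE}. The initial entropies converge, and relative entropy
is lower semicontinuous. So, for all $t\ge T$,
$$h_k(t)\le h_k(0)+\E\int_0^T\!\!\int_{TX}
\big(2\dv Y_s+2\langle Y_s,\beta v+\nabla W\rangle+|Y_s|^2\big)\,
d\Lambda_{x(s)}\,ds .$$
By (\ref{INMEAS}) and an integration by parts, the last term tends to
$-\int_0^T\!\int|Y_s|^2\rho_s\,dV\,ds$. By (\ref{DISS}) this equals
$\fcal(\rho_T)-\fcal(\rho_0)$.
\end{proof}

\begin{rem}
Lemma \ref{ENTROPY} follows the pattern of the lower bounds on
dissipation in the work of Sandier and Serfaty \cite{SS} on limits of
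gradient flows.
\end{rem}

Fix $\eta>0$, and let $A_k=\{x:d(\mu_x,\rho_\infty dV)\ge\eta\}$. By
(\ref{SAND}), Pinsker's inequality and the large deviation principle,
there is $c_\eta>0$ with $\gamma_k(A_k)\le e^{-c_\eta N}$ for large
$k$. The entropy inequality gives
$$P_t(A_k)\le\frac{Nh_k(t)+\log2}{c_\eta N}.$$
By Lemma \ref{ENTROPY} and the exponential decay proved in
\S\ref{LIMIT},
$$\limsup_{k\to\infty}\ \sup_{t\ge T}\ \E\,d(\mu_{x(t)},\rho_t\,dV)
\le\eta+C_\eta e^{-cT}.$$
The times $t\le T$ are covered by (\ref{FINITE}). Letting
$T\to\infty$ and then $\eta\to0$ proves (\ref{UNIF}), and with it
Theorem \ref{CHAOS}. \qed

\end{document}
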